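\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Maximal degenerations of Calabi--Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

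Consider a family of $n$-dimensional projective manifolds $X_t$ with trivial canonical class over a punctured curve. After a base change it can be completed by a reduced fiber $X_0$ in such a way that the total space $X$ has trivial canonical class and $(X,X_0)$ is dlt; see Paragraph \ref{notation}. The dual complex $\D(X_0)$ is then a polyhedron of dimension at most $n$, also known as the \emph{essential skeleton} of the family. The degeneration is \emph{maximal} if $\dim\D(X_0)=n$.

Mirror symmetry predicts that, for a maximal degeneration, $\D(X_0)$ is the base of a fibration of $X_t$ by real tori. The topological part of the conjectures of Kontsevich and Soibelman \cite{KS01,KS06} says what this base should be: the sphere $S^n$ if $X_t$ is Calabi--Yau in the strict sense, and $\C\PP^{n/2}$ if $X_t$ is hyperk\"ahler. This is known for $n\leq 3$. We settle the case $n=4$.

\begin{thm}\label{main}
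Let $X\to (0\in C)$ be a maximal degeneration of projective $4$-folds with trivial canonical class. Then $\D(X_0)$ is a closed PL $4$-manifold. Furthermore,
\begin{enumerate}
\item if $X_t$ is simply connected and $H^2(X_t,\OO_{X_t})=0$, then $\D(X_0)$ is homeomorphic to $S^4$;
\item if $X_t$ is an irreducible hyperk\"ahler manifold, then $\D(X_0)$ is homeomorphic to $\C\PP^2$.
\end{enumerate}
\end{thm}

We make no assumption on the singularities of $X_0$, nor on the deformation type of $X_t$.

The difficulty is local. The link of a vertex of $\D(X_0)$ is the dual complex of a log Calabi--Yau pair $(Y,\Delta)$, where $Y$ is a component of $X_0$. By the work of Koll\'ar and Xu \cite{KX16}, for $n=4$ such a link is a quotient of $S^3$ by a finite group. Nontrivial quotients do occur for log Calabi--Yau pairs, so they cannot be excluded by looking at $(Y,\Delta)$ alone. We show that they are incompatible with the smoothness of the nearby fibers. The argument works in every dimension.

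\begin{thm}\label{links}
Let $X\to (0\in C)$ be a maximal degeneration of projective $n$-folds with trivial canonical class, $n\geq 3$. Then the link of every vertex of $\D(X_0)$ is simply connected.
\end{thm}

The universal cover of the link comes from a ramified Galois cover $\tilde Y\to Y$. Since $\tilde Y$ is rationally connected, every element of the Galois group has holomorphic Lefschetz number $1$. On the other hand, we extend the cover to a formal neighborhood of $Y\setminus\Delta$ in $X$, and purity forces the extension to be \'etale away from the central fiber. Thus the fixed points disappear under deformation. The next result says that this cannot happen.

\begin{thm}\label{fixed}
Let $Y$ be a complex projective variety, $g$ an automorphism of finite order and $U\subset Y$ a $g$-invariant open set that contains every fixed point. Let $\fU$ be a formal scheme, flat and of finite type over $\C[[t]]$, with special fiber $U$. Assume that
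\begin{enumerate}
\item the action of $\langle g\rangle$ on $U$ extends to an action on $\fU$ over $\C[[t]]$, and
\item $t$ is nilpotent on the fixed point subscheme $\fU^g$.
\end{enumerate}
Then $\sum_i(-1)^i\tr\bigl(g\,|\,H^i(Y,\OO_Y)\bigr)=0$.
\end{thm}

It is important that only a neighborhood of the fixed locus is required to deform. In our application no deformation of the whole of $\tilde Y$ is available.

\begin{say}[Higher dimensions]
The first assertion of Theorem \ref{main} is sharp. For every $n\geq 5$ there are maximal degenerations whose dual complex is not a manifold, and for $n=4$ the same happens if $X_t$ is allowed to have terminal singularities; see Section \ref{examples}. The smooth examples have infinite fundamental group. We do not settle the conjecture for simply connected $X_t$ of dimension $\geq 5$.

The last step in the proof of (\ref{main}.1--2) is Freedman's classification, so we obtain a homeomorphism and not a PL homeomorphism.
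\end{say}

{\it History.} For K3 surfaces the conjecture is part of Kulikov's classification of degenerations \cite{Kul77}. Nicaise and Xu \cite{NX16} identified $\D(X_0)$ with the essential skeleton. They showed that in the maximal case it is a closed pseudo-manifold, and a rational homology sphere if $X_t$ is strict Calabi--Yau.

The closest earlier result is in \cite{KX16}, where the strict Calabi--Yau case is proved for $n\leq 3$, and for $n=4$ when $X_0$ is a simple normal crossing divisor. The latter hypothesis makes every component $Y$ smooth, hence simply connected, so that the cover $\tilde Y$ does not arise. The minimal model program does not produce such models in general.

In the hyperk\"ahler case, Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV18} proved that $\D(X_0)$ is simply connected and has the rational homology of a complex projective space. Brown and Mazzon \cite{BM19} obtained the homeomorphism for Hilbert schemes and generalized Kummer varieties of degenerating surfaces. For further results on dual complexes of log Calabi--Yau pairs see \cite{Mau20,FS23,MM24}.

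Two of our tools have classical antecedents. The holomorphic Lefschetz formula is the standard way to show that rationally connected manifolds and even dimensional strict Calabi--Yau manifolds are simply connected. Its local terms at singular points were related to Hilbert functions by Baum, Fulton and Quart \cite{BFQ79}, and the proof of Theorem \ref{fixed} builds on this. The depth argument that extends the cover across codimension $3$ goes back to Grothendieck \cite{SGA2} and Schlessinger \cite{Sch71}.

\begin{say}[Notation and Conventions]\label{notation}
The ground field is $\C$. For singularities of pairs we refer to \cite{KM98,Kol13}. The log canonical centers of a dlt pair are called its \emph{strata}. If $(Y,\Delta)$ is dlt and $\Delta$ is reduced, the dual complex $\D(\Delta)$ has one $(k-1)$-simplex for each stratum of codimension $k$. It depends only on the locus where $(Y,\Delta)$ is a simple normal crossing pair \cite{dFKX17}.

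A \emph{degeneration of projective $n$-folds with trivial canonical class} is a flat projective morphism $X\to(0\in C)$ from a normal variety to a smooth pointed curve such that
\begin{enumerate}
\item the fibers over $C\setminus\{0\}$ are smooth and connected of dimension $n$,
\item $X_0$ is reduced, $(X,X_0)$ is dlt and $K_X\sim 0$.
\end{enumerate}
We shrink $C$ freely, so $X_0=(t=0)$ for a local parameter $t$. Every smooth projective family with trivial canonical class over a punctured curve has such a completion after a finite base change \cite{Fuj11}. Any two completions are crepant birational, so their dual complexes are PL homeomorphic \cite[Prop.11]{dFKX17}; see \cite{NX16} for further base change.

A finite surjection of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension $1$.
\end{say}

\section{Links of vertices}

\begin{defn}
A \emph{maximal pair} is a projective dlt pair $(Y,\Delta)$ such that $\Delta$ is reduced, $K_Y+\Delta\sim 0$ and there is a $0$-dimensional stratum.
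\end{defn}

\begin{say}[Adjunction]\label{adjunction}
Let $X\to C$ be a maximal degeneration and $Y$ a component of $X_0$. Then $Y$ is normal and $(K_X+X_0)|_Y=K_Y+\Delta$, where $(Y,\Delta)$ is a dlt pair whose strata are the strata of $(X,X_0)$ properly contained in $Y$ \cite[4.16, 4.19]{Kol13}. Since $K_X+X_0$ is Cartier, $\Delta$ is integral, hence it is the reduced intersection of $Y$ with the other components. In particular
$$
Y\setminus\Delta\quad\mbox{is an open subscheme of}\quad X_0.
$$
All minimal strata of $(X,X_0)$ have the same dimension \cite[4.40]{Kol13}, thus $(Y,\Delta)$ is a maximal pair. By construction, $\D(\Delta)$ is the link of the vertex $v_Y\in\D(X_0)$, that is, a small neighborhood of $v_Y$ is the cone over $\D(\Delta)$.

In the same way, if $(Y,\Delta)$ is a maximal pair of dimension $\geq 2$, then each component of $\Delta$ is a maximal pair, and their dual complexes are the links of the vertices of $\D(\Delta)$.
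\end{say}

\begin{say}[Results of Koll\'ar and Xu]\label{KX}
Let $(Y,\Delta)$ be a maximal pair of dimension $n$. We use the following facts; see \cite[Thm.2 and Prop.19]{KX16}, and \cite[4.37]{Kol13} for connectedness.
\begin{enumerate}
\item $Y$ is rationally connected. Since it has rational singularities, this gives $H^i(Y,\OO_Y)=0$ for $i>0$.
\item If $n\geq 2$ then $\D(\Delta)$ is connected and $H^i(\D(\Delta),\Q)=0$ for $0<i<n-1$.
\item If $n\geq 3$ then $G:=\pi_1(\D(\Delta))$ is finite and there is a natural surjection $\pi_1(Y^{\rm sm})\to G$. If $(\tilde Y,\tilde\Delta)\to(Y,\Delta)$ is the corresponding quasi-\'etale Galois cover, then $\D(\tilde\Delta)$ is the universal cover of $\D(\Delta)$, with $G$ acting by deck transformations.
\end{enumerate}
In \cite{KX16}, statement (3) is given for the profinite completion of $G$, whose finiteness is obtained from a crepant model of Fano type. That $G$ itself is finite follows from Braun's theorem that the smooth locus of a variety of Fano type has finite fundamental group \cite{Bra21}. For Theorem \ref{main} the profinite version would be enough, since fundamental groups of $3$-manifolds are residually finite.
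\end{say}

The next lemma is essentially contained in \cite{KX16}. We include the short proof.

\begin{lem}\label{lowdim}
Let $(Y,\Delta)$ be a maximal pair of dimension $n$. If $n\leq 3$ then $\D(\Delta)$ is a PL sphere of dimension $n-1$. If $n=4$ then it is a closed, connected PL $3$-manifold.
\end{lem}

\begin{proof}
If $n=1$ then $Y\cong\PP^1$ and $\Delta$ consists of two points. For $2\leq n\leq 4$ the vertex links of $\D(\Delta)$ are spheres, by induction and Paragraph \ref{adjunction}. So $\D(\Delta)$ is a closed PL manifold, connected by (\ref{KX}.2). It remains to identify it when $n=3$. Its first Betti number is $0$ by (\ref{KX}.2), so we need only show that it is orientable.

Let $\omega$ be a generator of $\OO_Y(K_Y+\Delta)$. A triangle of $\D(\Delta)$ corresponds to a point $p$ where three components of $\Delta$ meet. An ordering $(S_1,S_2,S_3)$ of these gives an iterated residue of $\omega$ at $p$. This is a nonzero number, alternating in the ordering. Let $\Gamma\cong\PP^1$ be the component of $S_1\cap S_2$ through $p$, and $p'\in\Gamma\cap S_3'$ the other $0$-dimensional stratum on it. The residue of $\omega$ along $\Gamma$ generates $\OO_\Gamma(K_\Gamma+p+p')$ \cite[4.18]{Kol13}. Hence the residues for $(S_1,S_2,S_3)$ at $p$ and for $(S_1,S_2,S_3')$ at $p'$ are opposite.

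It follows that all the residues equal $\pm c$ for one number $c$. Orient each triangle by an ordering that gives $+c$. Two adjacent triangles then induce opposite orientations on their common edge.
\end{proof}

We need to know where the cover in (\ref{KX}.3) ramifies. A quasi-\'etale cover may be branched in codimension $2$, and such covers need not extend to deformations. This does not happen here.

\begin{prop}\label{cover}
Let $(Y,\Delta)$ be a maximal pair of dimension $n\geq 3$ and $G:=\pi_1(\D(\Delta))$. There are a maximal pair $(\tilde Y,\tilde\Delta)$, a Galois cover $\pi\colon\tilde Y\to Y$ with group $G$ and a closed subset $Z\subset Y$ such that
\begin{enumerate}
\item $\tilde\Delta=\pi^{-1}(\Delta)$ and $\pi$ is \'etale over $Y\setminus Z$,
\item $Z\cap\Delta=\emptyset$, and
\item $Z$ has codimension $\geq 3$ in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $U:=Y\setminus\Delta$. It is klt and $K_U\sim 0$, so it has canonical singularities. There are finitely many crepant exceptional divisors over $U$. Their centers on $Y$ lie in $\sing Y$, hence contain no stratum. By \cite[Cor.1.4.3]{BCHM10} there is a projective birational morphism $h\colon Y'\to Y$ whose exceptional divisors are exactly these. Then $h$ is an isomorphism over $Y^{\rm sm}$. Also, $h^{-1}(U)$ is terminal, hence smooth in codimension $2$.

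Set $\Delta':=h^{-1}_*\Delta$. Then $K_{Y'}+\Delta'=h^*(K_Y+\Delta)$, so the generic point of every lc center of $(Y',\Delta')$ lies over the simple normal crossing locus of $(Y,\Delta)$. Thus $(Y',\Delta')$ is a maximal pair and $\D(\Delta')=\D(\Delta)$.

Let $(\tilde Y',\tilde\Delta')\to(Y',\Delta')$ be the cover given by (\ref{KX}.3). Let $\pi\colon\tilde Y\to Y$ be the normalization of $Y$ in the function field of $\tilde Y'$ and $\tilde\Delta:=\pi^{-1}(\Delta)$. Over $Y^{\rm sm}$ the two covers agree and are \'etale. By \cite[5.20]{KM98}, $(\tilde Y,\tilde\Delta)$ is lc and its lc centers map onto strata of $(Y,\Delta)$. Therefore it is a maximal pair, and $\D(\tilde\Delta)=\D(\tilde\Delta')$ as $G$-complexes. Let $Z\subset Y$ be the image of the set of points with nontrivial stabilizer. Then (1) holds.

If $g\in G$ fixes a point of $\tilde\Delta$, then it preserves the smallest stratum through that point. So it fixes the barycenter of a simplex of $\D(\tilde\Delta)$. Deck transformations act freely, hence $g=1$. This proves (2).

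Finally set $W:=U\setminus h(\sing Y')$. The complement of $W$ in $U$ has codimension $\geq 3$ and $h^{-1}(W)\to W$ is a resolution. Since $W$ is klt, this map is an isomorphism on fundamental groups \cite{Tak03}. So the \'etale cover of $h^{-1}(W)$ given by $\tilde Y'$ is pulled back from an \'etale cover of $W$, which must be $\pi^{-1}(W)$. Thus $Z\cap W=\emptyset$, proving (3).
\end{proof}

\section{Fixed points in formal families}

In this section we prove Theorem \ref{fixed}. For a proper scheme $P$ with an automorphism $g$ of finite order and a $\langle g\rangle$-equivariant coherent sheaf $M$, set
$$
\chi_g(M):=\textstyle\sum_i(-1)^i\tr\bigl(g\,|\,H^i(P,M)\bigr).
$$
This is additive in equivariant exact sequences.

\begin{defn}\label{osc}
A sequence $a_k\in\C$ is \emph{oscillating} if there are roots of unity $\zeta_1,\dots,\zeta_r\neq 1$ and polynomials $p_1,\dots,p_r$ such that
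$$
a_k=\textstyle\sum_i\zeta_i^k\,p_i(k)\quad\mbox{for } k\gg 0.
$$
Oscillating sequences form a vector space. The sequences $\zeta^kk^m$ are linearly independent, so an oscillating sequence that is constant must be $0$.
\end{defn}

\begin{lem}\label{osc.lem}
Let $P$ be a proper $\C$-scheme with an automorphism $g$ of finite order and $L$ an equivariant line bundle. Assume that $g$ acts nontrivially on the fiber of $L$ over every fixed closed point. Then $\chi_g(M\otimes L^k)$ is oscillating for every equivariant coherent sheaf $M$.
\end{lem}

\begin{proof}
Let $R$ be the representation ring of $\langle g\rangle$ and $\mathfrak p$ the kernel of $\tr_g\colon R\to\C$. The localization theorem \cite[Thm.2.1]{Tho92} says that push forward from $P^g$ to $P$ induces an isomorphism on the Grothendieck groups of equivariant coherent sheaves, after localizing at $\mathfrak p$. Thus there is an $r\in R$ with $\tr_g(r)\neq 0$ such that
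$$
r\cdot[M]=\textstyle\sum_i\pm[M_i],
$$
where the $M_i$ are equivariant sheaves on $P^g$. We may assume that each $M_i$ lives on a single connected component of $P^g$ and that $g$ acts on it by a scalar $\lambda_i$. On that component $g$ acts on $L$ by a root of unity $\zeta_i\neq 1$. Hence
$$
\tr_g(r)\cdot\chi_g(M\otimes L^k)=\textstyle\sum_i\pm\lambda_i\,\zeta_i^k\,\chi(M_i\otimes L^k),
$$
and each $\chi(M_i\otimes L^k)$ is a polynomial in $k$.
\end{proof}

\begin{say}[Proof of Theorem \ref{fixed}]
Let $I\subset\OO_Y$ and $J\subset\OO_{\fU}$ be the ideal sheaves of the fixed point subschemes. On an invariant affine open set, each of them is generated by the functions $g^*\phi-\phi$. Equivalently, it is generated by the eigenfunctions of $g$ with eigenvalue $\neq 1$. Therefore $J\cdot\OO_U=I|_U$, and
\begin{enumerate}
\item for every fixed closed point $y$, the action of $g$ on $I\otimes k(y)$ and on $J\otimes k(y)$ does not have $1$ as an eigenvalue.
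\end{enumerate}
For every $k$ we have
$$
\chi_g(\OO_Y)=\chi_g(I^k)+\chi_g(\OO_Y/I^k).
$$
We show that both terms on the right are oscillating. By Definition \ref{osc}, the left hand side is then $0$.

{\it The first term.} Let $P:=\proj_Y\bigoplus_kI^k$. Then $\chi_g(I^k)=\chi_g(\OO_P(k))$ for $k\gg 0$. A fixed point of $P$ lies over a fixed point $y\in Y$, and the fiber of $\OO_P(1)$ there is an equivariant quotient of $I\otimes k(y)$. By (1), Lemma \ref{osc.lem} applies.

{\it The second term.} By assumption (\ref{fixed}.2), $J$ contains a power of $t$. So $J^k$ defines a scheme of finite type over $\C$. It is proper since its support is $Y^g$. In particular $\chi_g(\OO_{\fU}/J^k)$ is defined. Set $N_k:=(J^k:t)/J^k$. Since $t$ is $g$-invariant, the sequence
$$
0\to N_k\to\OO_{\fU}/J^k\stackrel{t}{\longrightarrow}\OO_{\fU}/J^k\to\OO_Y/I^k\to 0
$$
is exact and equivariant. The two middle terms cancel, giving
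$$
\chi_g(\OO_Y/I^k)=\chi_g(N_k).
$$

As $t$ is not a zero divisor, multiplication by $t$ identifies $\bigoplus_k(J^k:t)$ with the ideal $\bigoplus_k(J^k\cap t\OO_{\fU})$ of the Noetherian algebra $\bigoplus_kJ^k$. It is thus locally generated by finitely many elements, of degrees $\leq c$ for some $c$. This implies that $(J^k:t)\subset J^{k-c}$ for $k\geq c$, hence $J^cN_k=0$ for every $k$.

Consequently, for $0\leq i<c$,
$$
N^{(i)}:=\textstyle\bigoplus_kJ^iN_k/J^{i+1}N_k
$$
is an equivariant graded module of finite type over $\bigoplus_kJ^k/J^{k+1}$. It defines a coherent sheaf $M^{(i)}$ on the proper scheme $Q:=\proj_{\fU^g}\bigoplus_kJ^k/J^{k+1}$, and
$$
\chi_g(N_k)=\textstyle\sum_{i<c}\chi_g\bigl(M^{(i)}\otimes\OO_Q(k)\bigr)\quad\mbox{for } k\gg 0.
$$
The fiber of $\OO_Q(1)$ at a fixed point over $y$ is an equivariant quotient of $J\otimes k(y)$. By (1) and Lemma \ref{osc.lem}, the sequence $\chi_g(N_k)$ is oscillating. \qed
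\end{say}

\section{Extending the cover}

This is where the smoothness of the general fiber is used.

\begin{prop}\label{extend}
Let $X$ be a variety of dimension $n+1$ and $t$ a nonzero regular function on it such that $X$ is smooth where $t\neq 0$. Let $U$ be a normal, irreducible open subscheme of $(t=0)$ and $\pi\colon\tilde U\to U$ a Galois cover with group $G$. Assume that $\tilde U$ is irreducible, normal and Cohen--Macaulay, and that $\pi$ is \'etale outside a closed subset $Z\subset U$ of codimension $\geq 3$.

Then there is a formal scheme $\tilde\fU$, flat and of finite type over $\C[[t]]$ with special fiber $\tilde U$, such that
\begin{enumerate}
\item the $G$-action on $\tilde U$ extends to $\tilde\fU$ over $\C[[t]]$, and
\item for every $1\neq g\in G$, the function $t$ is nilpotent on $\tilde\fU^g$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Let $U_m$ be the open subscheme of $(t^{m+1}=0)$ with support $U$, and $\fU$ the formal scheme given by the $U_m$. Set $U_m^\circ:=U_m\setminus Z$ and let $j$ denote the inclusion of $U\setminus Z$ into $U$.

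A finite \'etale cover extends uniquely over a nilpotent thickening. So $\pi$ gives compatible sheaves of \'etale algebras $\cA^\circ_m$ on $U_m^\circ$, with $G$-action. These are flat over $\C[t]/(t^{m+1})$, thus we have exact sequences
$$
0\to\cA^\circ_0\stackrel{t^m}{\longrightarrow}\cA^\circ_m\to\cA^\circ_{m-1}\to 0.
$$
Since $\tilde U$ is Cohen--Macaulay, $\pi_*\OO_{\tilde U}$ has depth $\geq 3$ along $Z$. Hence $j_*\cA_0^\circ=\pi_*\OO_{\tilde U}$ and $R^1j_*\cA_0^\circ=0$. Setting $\cA_m:=j_*\cA^\circ_m$, we get exact sequences
$$
0\to\cA_0\to\cA_m\to\cA_{m-1}\to 0.
$$
In particular the $\cA_m$ are coherent. Multiplication by $t^m$ on $\cA_m$ is the composite of the surjection $\cA_m\to\cA_0$ with the injection $\cA_0\to\cA_m$. Therefore $\cA_m/t^m\cA_m=\cA_{m-1}$.

Thus $\cA:=\varprojlim\cA_m$ is a coherent $\OO_{\fU}$-algebra with $G$-action and $\cA/t\cA=\pi_*\OO_{\tilde U}$. A section of $\cA_m$ killed by $t$ maps to $0$ in $\cA_{m-1}$, because this holds over $U\setminus Z$. So $\cA$ has no $t$-torsion. We let $\tilde\fU$ be the formal spectrum of $\cA$ over $\fU$. It satisfies (1).

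{\it Step 2.} By faithful flatness and quasi-compactness, it is enough to check (2) after completing at a closed point $z\in U$. Set $R:=\hat\OO_{X,z}$ and let $A$ be the completion of $\cA$ at $z$; it is a finite $R$-algebra. The ring $R[1/t]$ is regular, since $X$ is excellent and smooth where $t\neq 0$.

The ring $A/tA$ is the product of the completed local rings of $\tilde U$ at the points over $z$, hence it is normal. As $t$ is a non-zero divisor in the Jacobson radical, $A$ is a product of normal local domains $A_i$ of dimension $n+1$. For the same reason $R$ is a normal domain of dimension $n+1$. So each $\spec A_i\to\spec R$ is finite and surjective.

Let $B\subset\spec R$ be the closed set over which $\spec A\to\spec R$ is not \'etale. Take a point of $(t=0)$ outside the preimage of $Z$. There $A/tA$ is \'etale over $R/tR$. By the local criterion of flatness, $A$ is flat over $R$ at that point, hence \'etale. Thus
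$$
\dim\bigl(B\cap(t=0)\bigr)\leq n-3\quad\mbox{and so}\quad\dim B\leq n-2.
$$
By the Zariski--Nagata theorem on the purity of the branch locus, $B$ has pure codimension $1$ in the regular scheme $\spec R[1/t]$. Therefore $B\subset(t=0)$.

Since $\spec A[1/t]$ is \'etale over $\spec R[1/t]$, the fixed locus of $g$ in it is open and closed. If it is not empty, then $g$ acts as the identity on some $A_i$. Then it acts as the identity on $A_i/tA_i$, and so on $\tilde U$, which means that $g=1$. Hence for $g\neq 1$ the fixed locus in $\spec A$ is supported in $(t=0)$. This proves (2).
\end{proof}

\section{The topology of the dual complex}

\begin{say}[Proof of Theorem \ref{links}]
Let $Y$ be a component of $X_0$. By Paragraph \ref{adjunction}, the link of $v_Y$ is $\D(\Delta)$ for a maximal pair $(Y,\Delta)$, and $U:=Y\setminus\Delta$ is open in $X_0=(t=0)$. Set $G:=\pi_1(\D(\Delta))$, let $\pi\colon\tilde Y\to Y$ be as in Proposition \ref{cover} and $\tilde U:=\pi^{-1}(U)$. Assume that there is an element $1\neq g\in G$.

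The variety $\tilde U$ is klt, hence Cohen--Macaulay. By (\ref{cover}.3), Proposition \ref{extend} applies to $\tilde U\to U$. It gives a flat, equivariant formal deformation $\tilde\fU$ of $\tilde U$ such that $t$ is nilpotent on $\tilde\fU^g$. By (\ref{cover}.2), every fixed point of $g$ on $\tilde Y$ lies in $\tilde U$. Thus Theorem \ref{fixed} shows that
$$
\chi_g(\OO_{\tilde Y})=0.
$$
However, $(\tilde Y,\tilde\Delta)$ is a maximal pair, so $\chi_g(\OO_{\tilde Y})=1$ by (\ref{KX}.1). This contradiction shows that $G$ is trivial. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{main}]
By Lemma \ref{lowdim} the link of every vertex of $\D(X_0)$ is a closed $3$-manifold, and by Theorem \ref{links} it is simply connected. By Perelman's theorem (see \cite{MT07}) and the uniqueness of PL structures in dimension $3$, it is PL homeomorphic to $S^3$. Hence $\D(X_0)$ is a closed PL $4$-manifold.

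There are surjections
$$
\pi_1(X_t)\to\pi_1(X_0)\to\pi_1(\D(X_0)),
$$
see \cite{KX16}. Indeed, over a small disc $X$ retracts to $X_0$, and $\pi_1(X\setminus X_0)\to\pi_1(X)$ is onto since $X$ is normal. The group $\pi_1(X\setminus X_0)$ is generated by $\pi_1(X_t)$ and a lift of the loop around $0$. As $X_0$ is reduced, this lift can be chosen in a local section, so it dies in $X$. The second map is onto since the strata are connected.

Thus $\D(X_0)$ is simply connected in cases (1) and (2), and so $H^2(\D(X_0),\Z)$ is torsion free.

By \cite{NX16,KX16} we have $\dim H^i(\D(X_0),\C)\leq h^i(X_t,\OO_{X_t})$. In case (1) this gives $H^2(\D(X_0),\Z)=0$. So $\D(X_0)$ is a homotopy $4$-sphere, hence homeomorphic to $S^4$ by \cite{Fre82}.

In case (2), $\D(X_0)$ has the rational homology of $\C\PP^2$ by \cite{KLSV18}. So its intersection form is $(1)$ for a suitable orientation. Its Kirby--Siebenmann invariant vanishes since it is a PL manifold. By \cite{Fre82} it is homeomorphic to $\C\PP^2$. \qed
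\end{say}

\begin{rem}
By the Beauville--Bogomolov decomposition, the only simply connected $4$-folds not covered by (\ref{main}.1--2) are products of two K3 surfaces. After a base change the family is then a product, and its skeleton is $S^2\times S^2$ by \cite{Kul77,BM19}.
\end{rem}

\begin{rem}
By the double suspension theorem of Cannon and Edwards, a polyhedral homology manifold of dimension $\geq 5$ is a topological manifold iff its vertex links are simply connected \cite{Edw80}. So for $n\geq 5$, Theorem \ref{links} shows that $\D(X_0)$ is a topological manifold as soon as it is an integral homology manifold.
\end{rem}

\section{Examples}\label{examples}

Let $E$ be the family of elliptic curves $y^2=x(x-1)(x-t)$. Its skeleton at $t=0$ is a circle and the skeleton of $E^n$ is the real torus $T^n$. The $2$-torsion point $(1,0)$ specializes to a smooth point of the nodal fiber. Therefore the translation $\tau$ by this point acts trivially on the skeleton. We use the fact that the skeleton of a quotient by a finite group that preserves the volume form is the quotient of the skeleton; see \cite{BM19}.

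\begin{exmp}
The $4$-fold $E^4/\pm 1$ has trivial canonical class and isolated terminal singularities. Its skeleton $T^4/\pm 1$ has $16$ points whose link is $\mathbb{RP}^3$. Thus Theorems \ref{main} and \ref{links} need the fibers to be smooth. Here the fixed points on the double cover $\tilde Y$ do deform; they give the singular points of the general fiber.
\end{exmp}

\begin{exmp}
For $n\geq 5$, let $\Z/2$ act on $E^4\times E^{n-4}$ by $(-1,\tau,\dots,\tau)$. The action is free and preserves the volume form. So the quotient is a family of projective manifolds with trivial canonical class, and its skeleton is
$$
(T^4/\pm 1)\times T^{n-4}.
$$
The link of a singular point is the $(n-4)$-fold suspension of $\mathbb{RP}^3$. It is simply connected, as Theorem \ref{links} requires, but it has $2$-torsion in its homology. Hence the skeleton is not a homology manifold.
\end{exmp}

\begin{thebibliography}{BCHM10}

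\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BFQ79]{BFQ79} P.~Baum, W.~Fulton and G.~Quart, \emph{Lefschetz--Riemann--Roch for singular varieties}, Acta Math. \textbf{143} (1979), 193--211.

\bibitem[BM19]{BM19} M.~Brown and E.~Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. \textbf{155} (2019), 1259--1300.

\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021), 845--896.

\bibitem[dFKX17]{dFKX17} T.~de~Fernex, J.~Koll\'ar and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017), 103--129.

\bibitem[Edw80]{Edw80} R.~D.~Edwards, \emph{The topology of manifolds and cell-like maps}, Proceedings of the ICM (Helsinki, 1978), 1980, 111--127.

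\bibitem[Fre82]{Fre82} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FS23]{FS23} S.~Filipazzi and R.~Svaldi, \emph{On the connectedness principle and dual complexes for generalized pairs}, Forum Math. Sigma \textbf{11} (2023); arXiv:2010.08018.

\bibitem[Fuj11]{Fuj11} O.~Fujino, \emph{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A \textbf{87} (2011), 25--30.

\bibitem[KLSV18]{KLSV18} J.~Koll\'ar, R.~Laza, G.~Sacc\`a and C.~Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier \textbf{68} (2018), 2837--2882.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

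\bibitem[KS01]{KS01} M.~Kontsevich and Y.~Soibelman, \emph{Homological mirror symmetry and torus fibrations}, Symplectic geometry and mirror symmetry, World Scientific, 2001, 203--263.

\bibitem[KS06]{KS06} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math. \textbf{244}, 2006, 321--385.

\bibitem[Kul77]{Kul77} V.~S.~Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 1008--1042.

\bibitem[KX16]{KX16} J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. \textbf{205} (2016), 527--557.

\bibitem[Mau20]{Mau20} M.~Mauri, \emph{The dual complex of log Calabi--Yau pairs on Mori fibre spaces}, Adv. Math. \textbf{364} (2020); arXiv:1808.03706.

\bibitem[MM24]{MM24} M.~Mauri and J.~Moraga, \emph{Birational complexity and dual complexes}, arXiv:2402.10136.

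\bibitem[MT07]{MT07} J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Amer. Math. Soc., 2007.

\bibitem[NX16]{NX16} J.~Nicaise and C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016), 1645--1667.

\bibitem[Sch71]{Sch71} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Tak03]{Tak03} S.~Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. \textbf{14} (2003), 825--836.

\bibitem[Tho92]{Tho92} R.~W.~Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992), 447--462.

\end{thebibliography}
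\end{document}
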